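\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,dsfont}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\one}{\mathds 1}
\newcommand{\negl}{\mathrm{neg}}
\newcommand*\diff{\mathop{}\!\mathrm{d}}

\title{Bernstein-von Mises theorems for log-concave posteriors\\ in nearly linear dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

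\begin{document}
\maketitle

\begin{abstract}
We prove Bernstein-von Mises theorems for log-concave posteriors whose dimension $d$ is almost as large as the sample size $n$. The loss is convex, with subgradients of norm $O(\sqrt d)$. It need not be differentiable or have a regression structure, and regularity is only required of population quantities. When $d\log^4 n=o(n)$, the posterior has Poincar\'e constant $O(1/n)$ for every log-concave prior, and we deduce a Bernstein-von Mises theorem for marginals of fixed dimension. When $d^2\log^2 n=o(n)$ and the scores are sub-exponential, the posterior probability of any fixed event is asymptotically the same as under a Gaussian likelihood, for arbitrary convex constraints, well-specified or not. For losses such as that of quantile regression, the approximation holds in total variation when $d^3=o(n)$. None of the three exponents can be improved, and the last condition is already necessary for median regression.
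\end{abstract}

\section{Introduction}

\subsection{Framework}\label{sec:framework}

Let $X,X_1,X_2,\ldots$ be i.i.d. random variables in a measurable space $\mathcal X$, and let $\Theta_0\subseteq\R^d$ be open and convex. We are given:
\begin{itemize}
\item a loss $\phi:\mathcal X\times\Theta_0\to\R$ that is convex in its second argument and has a finite mean $\Phi(\theta)=\E[\phi(X,\theta)]$;
\item a possibly improper prior density $e^{-V}$, where $V:\R^d\to\R\cup\{\infty\}$ is convex and lower semicontinuous, and $\{V<\infty\}$ is a subset of $\Theta_0$ with non-empty interior.
\end{itemize}
The posterior distribution is
$$Q_n(\diff\theta)\propto\exp\Big(-\sum_{i=1}^n\phi(X_i,\theta)-V(\theta)\Big)\diff\theta,$$
and it is defined arbitrarily when the right-hand side has infinite mass. The loss may be a negative log-likelihood, but it does not have to be.

We assume that $n\Phi+V$ has a minimizer $\theta^*$, that $\Phi$ is twice differentiable there and, after a linear change of coordinates, that $\nabla^2\Phi(\theta^*)=I_d$. Let $u=\nabla\Phi(\theta^*)$. If the prior is flat on a convex set $\Theta$, then $\theta^*$ minimizes $\Phi$ over $\Theta$. We allow $\theta^*$ to lie on the boundary and $u$ to be non-zero, so the well-specified, nearly misspecified and misspecified cases of \cite{brunel} are treated together.

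We write $\nabla\phi(x,\theta)$ for a measurable choice of subgradient, and we set
$$U(x)=\nabla\phi(x,\theta^*),\qquad Z_n=\theta^*-\frac1n\sum_{i=1}^nU(X_i).$$
The Bernstein-von Mises approximation of $Q_n$ keeps the prior and makes the likelihood Gaussian:
$$R_n(\diff\theta)\propto\exp\Big(-\frac n2\|\theta-Z_n\|^2-V(\theta)\Big)\diff\theta .$$
For $V=0$, this is $\mathcal N_d(Z_n,I_d/n)$.

The dimension, the loss, the prior and the law of $X$ may all depend on $n$. Only two constants, $K\geq1$ and $\rho\in(0,1]$, are fixed.

\begin{assumption}\label{ass:main}
The closed ball $B(\theta^*,\rho)$ lies in $\Theta_0$ and $\Phi$ is twice continuously differentiable on it. There is $L\geq\sqrt d$ such that, for all $\theta$ in that ball, all unit vectors $v$ and all $x\in\mathcal X$,
$$K^{-1}I_d\preceq\nabla^2\Phi(\theta)\preceq KI_d,\qquad \E\big[(v^\top(\nabla\phi(X,\theta)-u))^2\big]\leq K,\qquad \|\nabla\phi(x,\theta)-u\|\leq L.$$
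\end{assumption}

Set $\eta=L/\sqrt n$. In all our upper bounds, we assume that $n\geq3$ and
\begin{equation}\label{eq:regime}
\eta\log^2n\leq c_0,
\end{equation}
where $c_0>0$ is a sufficiently small constant depending only on $K$ and $\rho$. In the typical case $L=O(\sqrt d)$, this allows $d$ to be of order $n/\log^4n$.

Let $C_P(\nu)$ be the Poincar\'e constant of a probability measure $\nu$, that is, the least $A$ such that $\Var_\nu(f)\leq A\int\|\nabla f\|^2\diff\nu$ for all Lipschitz $f$. Our Bernstein-von Mises theorems all rest on the following result.

\begin{theorem}\label{thm:gap}
Let Assumption~\ref{ass:main} hold. With probability at least $1-n^{-10}$, the posterior is proper and
$$C_P(Q_n)\leq C/n,$$
where $C$ depends only on $K$ and $\rho$.
\end{theorem}

The order $1/n$ is that of the Gaussian limit. The usual curvature criterion does not give it: in quantile regression with a flat prior, the log-density of $Q_n$ is piecewise affine.

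Section~\ref{sec:marg} treats low-dimensional marginals of $Q_n$, Section~\ref{sec:events} the probabilities of fixed events, and Section~\ref{sec:full} the full posterior. Each of these sections also shows that its exponent of $d$ is optimal. Theorem~\ref{thm:gap} is proved in Appendix~\ref{app:gap}, and Appendix~\ref{app:lemmas} contains intermediate lemmas.

\subsection{Related work and contributions}

Our starting point is the work of Brunel \cite{brunel}, who shows that in fixed dimension, convexity can replace the classical smoothness conditions in the Bernstein-von Mises theorem. This includes the boundary situations studied earlier in \cite{bochkina}. The argument uses locally uniform convergence of convex functions and gives no information when $d$ grows.

In growing dimension, results for smooth models long required at least $d^3\ll n$ \cite{ghosal,panov}, until Katsevich \cite{katsevich} reached $d^2\ll n$. For non-smooth losses, Belloni and Chernozhukov \cite{belloni} and Tang and Yang \cite{tang} allow $d$ to be a fractional power of $n$. They do not need convexity, and they use empirical processes to expand the criterion uniformly over the region where the posterior concentrates. Rosa \cite{rosa} treats functionals of smooth models by Stein's method, under a uniform bound on the error made by linearizing the score. S\'aenz and Sur \cite{saenz} describe marginals when $d$ is proportional to $n$, using the structure of generalized linear models. Zou and Reeves \cite{zou} compare free energies and posterior second moments with those of a Gaussian surrogate. Sampling guarantees for smooth Gibbs measures under constraints are given in \cite{wangchenchewi}.

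We determine, up to logarithms, how far convexity carries the Bernstein-von Mises theorem. For regression with a convex Lipschitz loss (Example~\ref{ex:reg}), our results read as follows.
\begin{center}
\begin{tabular}{lll}
\hline
Object & Condition & Result\\
\hline
Poincar\'e constant of order $1/n$ & $d\log^4n\leq cn$ & Theorem~\ref{thm:gap}\\
Marginals of fixed dimension & $d\log^4n=o(n)$ & Theorem~\ref{thm:marg}\\
Probability of any fixed event & $d^2\log^2n=o(n)$ & Theorem~\ref{thm:events}\\
Full posterior, in total variation & $d^3=o(n)$ & Theorem~\ref{thm:full}\\
\hline
\end{tabular}
\end{center}
The last condition is necessary for median regression. Hence the condition $d^2\ll n$ of the smooth theory does not extend to non-smooth losses, and no argument that first approximates $Q_n$ by $R_n$ in total variation can go past $d\asymp n^{1/3}$. We are not aware of an earlier Bernstein-von Mises theorem, or of an optimal-order spectral gap, for general non-smooth convex losses in nearly linear dimension.

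Several tools are borrowed. Leaving one observation out and interpolating between two Gibbs measures are standard in spin glass theory \cite{talagrand}; see \cite{elkaroui,saenz,zou} for statistical uses. The log-Sobolev inequality is used to bound total variation as in \cite{kasprzak,katsevich}. Conditioning on a Gaussian observation of the parameter is the basic step of stochastic localization \cite{eldan}, and we rely on a theorem of E.~Milman \cite{milman09}. Our main new ingredient is a recursion, in the sample size, for the expected number of small eigenvalues of the Langevin generator of the posterior. Convexity replaces smoothness through one observation: the Hessian of a single loss may be a singular measure, but it is positive, so a weight close to $1$ hardly changes its mean.

\subsection{Notation}\label{sec:notation}

We write $\nu(f)=\int f\diff\nu$ and $\TV(\nu,\nu')=\sup_A|\nu(A)-\nu'(A)|$. The norm $\|\cdot\|$ is the Euclidean or operator norm, and $B_r=B(0,r)$. Constants $c,C>0$ depend only on $K$ and $\rho$ and may change from line to line.

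A quantity is \emph{negligible}, written $\negl$, if for any exponent $\gamma$ fixed in advance it is $O(n^{-\gamma})$, provided the constants in front of $\log n$ in our truncation levels are large enough and $c_0$ is then small enough. Negligible quantities remain so after multiplication by a fixed power of $n$. We do this finitely many times, so one universal $\gamma$ suffices. Note that \eqref{eq:regime} forces $n$ to be large and $d\leq n$.

\paragraph{Reduction.}
In all proofs, we translate so that $\theta^*=0$, and we replace $\phi(x,\theta)$ by $\phi(x,\theta)-u^\top\theta$ and $V(\theta)$ by $V(\theta)-V(0)+nu^\top\theta$. This changes neither the posterior nor its approximations. Since $-nu$ was a subgradient of $V$ at $\theta^*$, we then have
$$\theta^*=0,\qquad \nabla\Phi(0)=\E[U(X)]=0,\qquad V\geq V(0)=0.$$
The remainder of the quadratic expansion is denoted by
$$h(x,\theta)=\phi(x,\theta)-\phi(x,0)-\theta^\top U(x)-\|\theta\|^2/2 .$$

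\paragraph{Localized posteriors.}
Given a closed convex set $D$ with $B_{\rho/5}\subseteq D\subseteq B_{\rho/2}$, let $\mu_m$ have density proportional to $\exp(-\sum_{i\leq m}\phi(X_i,\cdot)-V)\one_D$. By Lemma~\ref{lem:loc} and Proposition~\ref{prop:gap}, for $m\in\{n-1,n\}$,
\begin{equation}\label{eq:inputs}
\E[\TV(Q_n,\mu_n)]=\negl,\qquad \E[\mu_m(\|\theta\|^4)]\leq C\eta^4,\qquad \PP\big(C_P(\mu_m)>C/n\big)=\negl .
\end{equation}

\paragraph{Leaving one observation out.}
In Sections~\ref{sec:marg} and~\ref{sec:events}, we write $\mu=\mu_{n-1}$ and $X=X_n$, and $\E_X$ integrates over $X_n$ only. Let $w=\diff\mu_n/\diff\mu$. Let $\tilde w$ be $w$ clipped to $[1-\tau,1+\tau]$, where $\tau=C_1\eta\log n$ and $C_1$ is a large constant. On the event $\cA=\{C_P(\mu)\leq C/n\}$, Lemma~\ref{lem:weight} and \eqref{eq:regime} give
\begin{equation}\label{eq:w}
\|w-\tilde w\|_{L^2(\mu)}=\negl,\qquad \tau\leq\sqrt\eta\leq\tfrac12,\qquad |v^\top\nabla\tilde w|\leq2|v^\top\nabla\phi(X,\cdot)|\ \text{ a.e., for all } v .
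\end{equation}
By Lemma~\ref{lem:dual}, on $\cA$, every bounded $f$ that does not depend on $X_n$ satisfies
\begin{equation}\label{eq:dual}
\E_X\big[\Cov_\mu(\tilde w,f)^2\big]\leq\frac Cn\Var_\mu(f).
\end{equation}
The functions that we integrate against $\mu$ and $\mu_n$ in these two sections are bounded by a power of $n$. Therefore, restricting expectations to $\cA$ and replacing $w$ by $\tilde w$ only create negligible errors.

\section{Low-dimensional marginals}\label{sec:marg}

To identify the limit, we need a modulus of continuity at $\theta^*$.

\begin{assumption}\label{ass:omega}
There is a concave, non-decreasing function $\omega:\R_+\to\R_+$ such that, for all $\theta\in B(\theta^*,\rho)$ and all unit vectors $v$,
$$\|\nabla^2\Phi(\theta)-I_d\|^2+\E\big[(v^\top(\nabla\phi(X,\theta)-U(X)))^2\big]\leq\omega(\|\theta-\theta^*\|).$$
\end{assumption}

We set $\varepsilon_n=\sqrt{\omega(\eta)+\eta}$. At times, we also use the condition
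\begin{equation}\label{eq:lip}
\|\nabla^2\Phi(\theta)-I_d\|\leq K\|\theta-\theta^*\|,\qquad\forall\theta\in B(\theta^*,\rho).
\end{equation}

\begin{example}\label{ex:reg}
Let $X=(\xi,Y)$ and $\phi(X,\theta)=\ell(Y-\xi^\top\theta)-\ell(Y)$, where $\ell$ is a fixed convex Lipschitz function, such as the check loss. In the coordinates where $\nabla^2\Phi(\theta^*)=I_d$, suppose that $\|\xi\|\leq C\sqrt d$ and $\E|v^\top\xi|^3\leq C$ for all unit $v$. Suppose also that the conditional density $p(\cdot\,|\,\xi)$ of $Y$ is uniformly bounded and Lipschitz. Since $\ell''$ is a finite measure,
$$\nabla^2\Phi(\theta)=\E\Big[\xi\xi^\top\!\int p(\xi^\top\theta+s\,|\,\xi)\,\ell''(\diff s)\Big],\qquad \E\big[(\ell'(Y-a)-\ell'(Y-a'))^2\,\big|\,\xi\big]\leq C|a-a'| .$$
By H\"older's inequality, Assumptions~\ref{ass:main} and~\ref{ass:omega} and \eqref{eq:lip} hold for a small constant $\rho$, with $L=O(\sqrt d)$ and $\omega(r)=Cr$. Thus $\varepsilon_n=O((d/n)^{1/4})$.
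\end{example}

Let $E\subseteq\R^d$ be any deterministic linear subspace, of dimension $k\geq 1$, and let $P$ be the orthogonal projection onto $E$. The parameter of interest is $P\theta$, and $Q_n^E$ denotes its posterior distribution. In this section, we assume that
\begin{equation}\label{eq:prior}
V(\theta)=V_E(P\theta)+V_\perp(\theta-P\theta)+W(\theta),
\end{equation}
where the three functions are convex and lower semicontinuous, and $W$ is finite and $L$-Lipschitz on $B(\theta^*,\rho)$. The functions $V_E$ and $V_\perp$ may encode arbitrary convex constraints. With $L$ of order $\sqrt d$, the term $W$ covers the Laplace prior $W(\theta)=\|A\theta\|_1$, for a $d\times d$ matrix $A$ of bounded norm. It also covers the Gaussian prior $W(\theta)=\|A\theta\|^2/2$ if $\|\theta^*\|=O(\sqrt d)$.

\begin{theorem}\label{thm:marg}
Let Assumptions~\ref{ass:main} and~\ref{ass:omega} and \eqref{eq:prior} hold. There is a deterministic vector $\beta_n\in\R^d$ such that the distribution on $E$ given by
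$$R_n^E(\diff z)\propto\exp\Big(-\frac n2\|z-P(Z_n+\beta_n)\|^2-V_E(z)\Big)\diff z$$
satisfies
$$\E\big[\TV(Q_n^E,R_n^E)\big]\leq C\sqrt k\,\varepsilon_n .$$
Moreover, $\|\beta_n\|\leq C\eta\varepsilon_n$, and $\|\beta_n\|\leq C\eta^2\log n$ if \eqref{eq:lip} holds.
\end{theorem}

In Example~\ref{ex:reg}, the bound is $C(k^2d/n)^{1/4}$. When $V_E=0$, the limit is the classical Gaussian law, up to a shift that does not depend on the data. This has the following frequentist consequence.

\begin{corollary}\label{cor:cover}
Let Assumptions~\ref{ass:main} and~\ref{ass:omega} hold with $V=0$, $L=O(\sqrt d)$ and a fixed $\omega$ such that $\omega(0+)=0$. Assume the information identity $\Cov(U(X))=I_d$, and let $d\log^4n=o(n)$. For any deterministic unit vectors $v_n$, the equal-tailed credible interval of level $1-\alpha$ for $v_n^\top\theta$ contains $v_n^\top(\theta^*+\beta_n)$ with probability tending to $1-\alpha$. The same is true of $v_n^\top\theta^*$ in each of the following cases:
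\begin{itemize}
\item[(i)] the processes $t\mapsto\phi(X,\theta^*+t)-\phi(X,\theta^*)$ and $t\mapsto\phi(X,\theta^*-t)-\phi(X,\theta^*)$ have the same law;
\item[(ii)] \eqref{eq:lip} holds and $d^2\log^2n=o(n)$.
\end{itemize}
\end{corollary}

Case (i) includes regression with Laplace errors. There, credible intervals are asymptotically exact for every $d=o(n/\log^4n)$.

The proof of Theorem~\ref{thm:marg} does not expand the log-likelihood. It shows that each coordinate of the score is almost affine on average under the posterior.

\begin{proposition}\label{prop:lin}
Let Assumptions~\ref{ass:main} and~\ref{ass:omega} hold and, after the reduction of Section~\ref{sec:notation}, set $\beta_n=-\E[\mu_n(\nabla h(X_n,\cdot))]$. Then $\beta_n$ satisfies the bounds of Theorem~\ref{thm:marg} and, for every unit vector $v$,
$$\E\bigg[\int\Big(\sum_{i=1}^nv^\top\nabla\phi(X_i,\theta)-nv^\top(\theta-Z_n-\beta_n)\Big)^2\mu_n(\diff\theta)\bigg]\leq Cn\varepsilon_n^2 .$$
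\end{proposition}

\begin{proof}
Let $g_i=v^\top\nabla h(X_i,\cdot)$, $\Gamma_m=\sum_{i\leq m}g_i$, $g=g_n$ and $\bar g=\mu_n(g)$. The quantity being squared is $\Gamma_n-\E[\mu_n(\Gamma_n)]$. Hence, we must bound $\mathcal V+\Var(\mu_n(\Gamma_n))$, where $\mathcal V=\E[\Var_{\mu_n}(\Gamma_n)]$. We also let $\mathcal V'=\E[\Var_\mu(\Gamma_{n-1})]$.

By \eqref{eq:inputs} and concavity, $\E[\mu(\omega(\|\theta\|))]\leq\omega(C\eta)\leq C\omega(\eta)$. Since $\mu$ is independent of $X$ and $\tilde w\leq2$, Assumption~\ref{ass:omega} yields
\begin{equation}\label{eq:g2}
\E[\mu(g^2)]\leq C\varepsilon_n^2,\qquad \E[\bar g^2]\leq\E[\mu_n(g^2)]\leq2\E[\mu(g^2)]+\negl\leq C\varepsilon_n^2 .
\end{equation}

\emph{Step 1: the mean effect of one observation.} Let $b(\theta)=\E_X[\tilde w(\theta)(g(\theta)-\bar g)]$. We claim that
\begin{equation}\label{eq:b}
\E[\one_\cA\Var_\mu(b)]\leq C\varepsilon_n^2/n .
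\end{equation}
Let $\phi^\epsilon$ and $\Phi^\epsilon$ be the convolutions of $\phi$ and $\Phi$, in $\theta$, with a smooth probability density supported in $B_\epsilon$. Put $g^\epsilon(\theta)=v^\top(\nabla\phi^\epsilon(X,\theta)-U(X)-\theta)$ and $b^\epsilon=\E_X[\tilde w(g^\epsilon-\bar g)]$. The function $b^\epsilon$ is Lipschitz and, for a unit vector $v'$, almost everywhere,
$$v'^\top\nabla b^\epsilon=v'^\top(\nabla^2\Phi^\epsilon-I_d)v+\E_X\big[(\tilde w-1)\,v'^\top(\nabla^2\phi^\epsilon-I_d)v\big]+\E_X\big[(v'^\top\nabla\tilde w)(g^\epsilon-\bar g)\big].$$
Because $\nabla^2\phi^\epsilon\succeq0$, the Cauchy-Schwarz inequality gives
\begin{equation}\label{eq:psd}
\E_X|v'^\top\nabla^2\phi^\epsilon\, v|\leq(v'^\top\nabla^2\Phi^\epsilon\, v')^{1/2}(v^\top\nabla^2\Phi^\epsilon\, v)^{1/2}\leq K .
\end{equation}
So the second term is at most $(K+1)\tau$ in absolute value. By \eqref{eq:w}, the square of the third is at most $4K\E_X[(g^\epsilon-\bar g)^2]$. We apply the Poincar\'e inequality to $b^\epsilon$ and let $\epsilon\to0$. Since $g^\epsilon\to g$ boundedly and almost everywhere, we obtain, on $\cA$,
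$$\Var_\mu(b)\leq\frac Cn\,\mu\Big(\|\nabla^2\Phi-I_d\|^2+\tau^2+\E_X[(g-\bar g)^2]\Big).$$
Now \eqref{eq:b} follows from \eqref{eq:g2} and $\tau^2\leq\eta$.

\emph{Step 2: fluctuations under the posterior.} By exchangeability,
$$\mathcal V=n\E[\Var_{\mu_n}(g)]+n\E[\Cov_{\mu_n}(g,\Gamma_{n-1})].$$
The function $w(g-\bar g)$ has mean zero under $\mu$, so $\Cov_{\mu_n}(g,\Gamma_{n-1})=\Cov_\mu(w(g-\bar g),\Gamma_{n-1})$. On $\cA$, its expectation over $X$ is $\Cov_\mu(b,\Gamma_{n-1})+\negl$. By \eqref{eq:g2} and \eqref{eq:b},
$$\mathcal V\leq Cn\varepsilon_n^2+C\varepsilon_n\sqrt{n\mathcal V'} .$$
On the other hand, since $\tilde w\geq1/2$, we have on $\cA$
$$\Var_\mu(\Gamma_{n-1})\leq2\mu\big(\tilde w\,(\Gamma_{n-1}-\mu_n(\Gamma_{n-1}))^2\big)=2\Var_{\mu_n}(\Gamma_n-g)+\negl .$$
Thus $\mathcal V'\leq4\mathcal V+C\varepsilon_n^2$. Together, the two inequalities give $\mathcal V+\mathcal V'\leq Cn\varepsilon_n^2$.

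\emph{Step 3: fluctuations due to the data.} We have $\mu_n(\Gamma_n)-\mu(\Gamma_{n-1})=\bar g+\Cov_\mu(w,\Gamma_{n-1})$, and $\mu(\Gamma_{n-1})$ does not depend on $X_n$. By the Efron-Stein inequality, \eqref{eq:g2} and \eqref{eq:dual},
$$\Var(\mu_n(\Gamma_n))\leq n\E\big[(\bar g+\Cov_\mu(w,\Gamma_{n-1}))^2\big]\leq Cn\varepsilon_n^2+C\mathcal V'\leq Cn\varepsilon_n^2 .$$

\emph{Step 4: the shift.} We have $-v^\top\beta_n=\E[\mu(g)]+\E[\mu((\tilde w-1)g)]+\negl$. Here, $\E_X[g(\theta)]=v^\top(\nabla\Phi(\theta)-\theta)$, and $\E_X|g(\theta)|\leq C\|\theta\|$ by Lemma~\ref{lem:h}. Hence,
$$\|\beta_n\|\leq\E\big[\mu(\|\nabla\Phi(\theta)-\theta\|)\big]+C\tau\eta .$$
Finally, $\|\nabla\Phi(\theta)-\theta\|$ is at most $\|\theta\|\,\omega(\|\theta\|)^{1/2}$, and it is at most $K\|\theta\|^2$ under \eqref{eq:lip}. Both bounds on $\beta_n$ follow from \eqref{eq:inputs} and the Cauchy-Schwarz inequality.
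\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:marg}]
Suppose that $\nu$ has density $e^{-F}$, where $F-n\|\cdot\|^2/2$ is convex, possibly with infinite values. The log-Sobolev inequality \cite{bobkov} and Pinsker's inequality give
\begin{equation}\label{eq:lsi}
\TV(\nu',\nu)^2\leq\frac1{4n}\,\nu'\Big(\big\|\nabla\log\tfrac{\diff\nu'}{\diff\nu}\big\|^2\Big)
\end{equation}
whenever $\log(\diff\nu'/\diff\nu)$ is Lipschitz.

Take $D=D_E\times D_\perp$, the product of the centered balls of radius $\rho/4$ in $E$ and $E^\perp$, and take $\beta_n$ from Proposition~\ref{prop:lin}. To bound the total variation distance, we may assume that $\varepsilon_n\leq1$. Let $F=\sum_{i\leq n}\phi(X_i,\cdot)+W$. The marginal $\mu_n^E$ of $\mu_n$ has density proportional to $e^{-F_E-V_E}\one_{D_E}$, where
$$e^{-F_E(z)}=\int_{D_\perp}e^{-F(z+z')-V_\perp(z')}\diff z' .$$
The function $F_E$ is Lipschitz on $D_E$. For almost every $z$, its gradient is the conditional mean of $P\nabla F$ given $P\theta=z$. Let $\bar R$ be $R_n^E$ conditioned on $D_E$. By \eqref{eq:lsi} and Jensen's inequality,
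$$\TV(\mu_n^E,\bar R)^2\leq\frac1{4n}\,\mu_n\Big(\big\|P\big(\nabla F(\theta)-n(\theta-Z_n-\beta_n)\big)\big\|^2\Big).$$
Summing Proposition~\ref{prop:lin} over an orthonormal basis of $E$, and using $\|\nabla W\|\leq L$, we see that the right-hand side has expectation at most $Ck\varepsilon_n^2+\eta^2\leq Ck\varepsilon_n^2$.

By \eqref{eq:inputs}, it remains to bound $\TV(\bar R,R_n^E)=R_n^E(E\setminus D_E)$. Since $V$ is minimal at $0$, we have $V_E(z)\geq V_E(0)-L\|z\|$ near $0$, and therefore on all of $E$ by convexity. Comparing the density of $R_n^E$ at its mode $z_0$ and at $0$ gives $\|z_0\|\leq2\|Z_n+\beta_n\|+2L/n$. Thus $\E\|z_0\|^2\leq C\eta^2$. By strong log-concavity, $R_n^E(\|z-z_0\|^2)\leq k/n\leq\eta^2$. Markov's inequality then yields $\E[R_n^E(E\setminus D_E)]\leq C\eta^2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cover}]
By Theorem~\ref{thm:marg}, the posterior quantiles of $\sqrt n\,v_n^\top(\theta-Z_n-\beta_n)$ converge in probability to those of $\mathcal N(0,1)$. Moreover, $\sqrt n\,v_n^\top(Z_n-\theta^*)$ has variance $1$ and is a sum of centered i.i.d. terms bounded by $\eta\to0$. It is therefore asymptotically $\mathcal N(0,1)$, which proves the first claim. In case (ii), $\sqrt n\|\beta_n\|\to0$. In case (i), write $\beta_n=\E[\mu_n(\theta-\nabla\phi(X_n,\theta))]$ after the reduction. The map $\theta\mapsto-\theta$ preserves $D$ and the law of the losses, up to additive constants, and changes the sign of this expression. Hence $\beta_n=0$.
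\end{proof}

\begin{remark}\label{rem:radial}
The exponent of $d$ in Theorem~\ref{thm:marg} is optimal, even without randomness. Take $V=0$ and $\phi(x,\theta)=\|\theta\|^2/2+\|\theta\|^3/3$. Integration by parts gives $Q_n(\|\theta\|^2+\|\theta\|^3)=d/n$, so $s=Q_n(\|\theta\|^2)$ satisfies $s+s^{3/2}\leq d/n$. If $d/n$ is bounded away from $0$, the posterior variance $ns/d$ of $\sqrt n\,\theta_1$ stays below a constant smaller than $1$. Its law then remains at a positive distance from all Gaussian laws with unit variance.
\end{remark}

\section{Probabilities of fixed events}\label{sec:events}

We now drop \eqref{eq:prior}. The prior is an arbitrary log-concave one, and the event of interest may involve all the coordinates.

\begin{theorem}\label{thm:events}
Let Assumption~\ref{ass:main} and \eqref{eq:lip} hold. Assume that $\E[\exp(|v^\top(\nabla\phi(X,\theta)-u)|/K)]\leq2$ for all $\theta\in B(\theta^*,\rho)$ and all unit vectors $v$. Then
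$$\sup_{A\subseteq\R^d\ \mathrm{Borel}}\E\big|Q_n(A)-R_n(A)\big|\leq C\Big(\frac{L^2\log n}{\sqrt n}\Big)^{1/4}.$$
\end{theorem}

For $L=O(\sqrt d)$, the bound vanishes when $d^2\log^2n=o(n)$. In Example~\ref{ex:reg}, the additional assumption holds if the variables $v^\top\xi$ are uniformly sub-exponential.

The set $A$ may not depend on the data. It can, however, be $\{\theta:\psi(\theta)\leq\psi(\theta^*)\}$ or $\{\theta:\psi(\theta)<\psi(\theta^*)\}$, for any measurable functional $\psi$. The posterior probabilities of these two sets decide whether an equal-tailed credible interval for $\psi(\theta)$ contains $\psi(\theta^*)$.

\begin{proof}
Take $D=B_{\rho/2}$ and $f=\one_A$. For $s\in[0,1]$, consider the loss
$$\phi_s(x,\theta)=\theta^\top U(x)+\|\theta\|^2/2+s\,h(x,\theta).$$
It is a convex combination of $\phi(x,\cdot)-\phi(x,0)$ and a convex quadratic function. It satisfies Assumption~\ref{ass:main} with the same $\theta^*$ and $\rho$, after $K$ and $L$ are multiplied by a universal constant. Hence, \eqref{eq:inputs}--\eqref{eq:dual} apply to its localized posteriors $\mu_m^s$, uniformly in $s$. The measures $\mu_n^1$ and $\mu_n^0$ are the localized versions of $Q_n$ and $R_n$.

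Let $\Delta_m^s=\mu_m^s(f)-\mu_m^0(f)$. It is enough to bound $\E[(\Delta_n^1)^2]$. By exchangeability,
\begin{equation}\label{eq:deriv}
\frac{\diff}{\diff s}\E[(\Delta_n^s)^2]=-2n\E[\Delta_n^s\,\kappa],\qquad\text{where }\kappa=\Cov_{\mu_n^s}(f,h(X_n,\cdot)).
\end{equation}
Fix $s$ and use the leave-one-out notation for the loss $\phi_s$. Write $h=h(X,\cdot)$, $\bar h=\mu(wh)$ and $a=\tilde w(h-\bar h)$. On $\cA$, we have $\kappa=\Cov_\mu(f,a)+\negl$, and
$$v^\top\nabla a=v^\top\nabla h+(\tilde w-1)\,v^\top\nabla h+(v^\top\nabla\tilde w)(h-\bar h).$$

Set $S(\theta)=\|\theta\|^2+\mu(\|\cdot\|^2)+\eta^2$. On $\cA$, Lemma~\ref{lem:h} and $\tilde w\leq2$ give
$$\E_X|v^\top\nabla h|\leq C\sqrt S,\qquad \E_X|h-\bar h|\leq CS,\qquad \E_X[(h-\bar h)^2]\leq CS .$$
By \eqref{eq:lip}, $|\E_X[v^\top\nabla h]|\leq KS$. For almost every $\theta$ and each unit $v$, the variables $|v^\top\nabla h|$ and $|v^\top\nabla\tilde w|$ are at most $CL$. By the exponential moment assumption, they are at most $C\log n$ outside an event of negligible probability. Since $\tau\leq C\sqrt S\log n$, we obtain
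$$\|\nabla\E_X[a]\|\leq CS\log n,\qquad \sup_{\|v\|=1}\E_X[(v^\top\nabla a)^2]\leq C\big(\sqrt S\log n+S\log^2n\big).$$
By \eqref{eq:inputs}, $\E[\mu(S^2)]\leq C\eta^4$. The Poincar\'e inequality and Lemma~\ref{lem:dual} therefore give, respectively,
$$\E\big|\E_X[\kappa]\big|\leq\frac{C\eta^2\log n}{\sqrt n},\qquad \E[\kappa^2]\leq\frac{C\eta\log n}{n}.$$

Next, $\mu_n^s(f)-\mu_{n-1}^s(f)=\Cov_\mu(w,f)$. Applying \eqref{eq:dual} at $s$ and at $0$ yields $\E[(\Delta_n^s-\Delta_{n-1}^s)^2]\leq C/n$. Since $\Delta_{n-1}^s$ is bounded by $1$ and does not depend on $X_n$,
$$n\big|\E[\Delta_n^s\kappa]\big|\leq n\E\big|\E_X[\kappa]\big|+n\big(\E[(\Delta_n^s-\Delta_{n-1}^s)^2]\,\E[\kappa^2]\big)^{1/2}\leq C\sqrt n\,\eta^2\log n+C\sqrt{\eta\log n}.$$
This is at most $C(\zeta+\sqrt\zeta)$, where $\zeta=L^2\log n/\sqrt n$. We may assume that $\zeta\leq1$. Integrating \eqref{eq:deriv} from $\Delta_n^0=0$ gives $\E[(\Delta_n^1)^2]\leq C\sqrt\zeta$, which concludes the proof.
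\end{proof}

\begin{remark}
The condition $d^2=o(n)$ is necessary in general. In the model of Remark~\ref{rem:radial}, $Q_n$ and $R_n$ are deterministic, so the left-hand side in Theorem~\ref{thm:events} equals $\TV(Q_n,R_n)$. Under $R_n$, the variable $\log(\diff Q_n/\diff R_n)$ is a constant minus $\chi_d^3/(3\sqrt n)$, where $\chi_d$ has the chi distribution with $d$ degrees of freedom. As $d\to\infty$, $(\chi_d^3-d^{3/2})/(3d)$ converges in law to $\mathcal N(0,1/2)$. The log-ratio thus fluctuates at scale $d/\sqrt n$, and it cannot tend to $0$ unless $d^2=o(n)$.
\end{remark}

\section{Full posterior}\label{sec:full}

When the supremum over events is taken inside the expectation, the lack of smoothness changes the threshold.

\begin{theorem}\label{thm:full}
\begin{itemize}
\item[(i)] Let Assumptions~\ref{ass:main} and~\ref{ass:omega} hold. For every log-concave prior as in Section~\ref{sec:framework},
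$$\E[\TV(Q_n,R_n)]\leq CL\varepsilon_n .$$
In Example~\ref{ex:reg}, the right-hand side is $O((d^3/n)^{1/4})$.
\item[(ii)] Let $Y=\xi^\top\theta^*+e$, where $\xi$ is uniform on $\{-1,1\}^d$ and $e$ is an independent standard Laplace variable. Let $\phi(X,\theta)=|Y-\xi^\top\theta|$, $V=0$ and $d\log^4n=o(n)$. Then $\TV(Q_n,R_n)\to0$ in probability if and only if $d^3=o(n)$.
\end{itemize}
\end{theorem}

The model in (ii) is well-specified and satisfies the assumptions of Theorems~\ref{thm:gap}--\ref{thm:events}. For $d=\lfloor n^{2/5}\rfloor$, say, $Q_n$ and $R_n$ agree asymptotically on every fixed event, but not in total variation.

\begin{remark}
In fixed dimension, \cite{brunel} leaves two situations open: misspecification with a general convex support, and priors that vanish at the limiting parameter. For losses with locally bounded subgradients, (i) reduces both to the Gaussian experiment, with no condition on the boundary of the support. Unlike \cite{brunel}, we keep $V$ in the approximation and do not replace it by a tangent object.
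\end{remark}

\begin{proof}
(i) Apply Theorem~\ref{thm:marg} with $E=\R^d$ and $V_E=V$. By \eqref{eq:lsi}, $\TV(R_n^E,R_n)\leq\sqrt n\|\beta_n\|/2\leq CL\varepsilon_n$. Since $\sqrt d\leq L$, the claim follows.

(ii) Take $\theta^*=0$. The model falls under Example~\ref{ex:reg}, with $\nabla^2\Phi(0)=I_d$ and $\eta=\sqrt{d/n}$. Hence, (i) gives sufficiency.

Now suppose that $d^3/n$ is bounded away from $0$ along a subsequence. Let $z_i=\mathrm{sign}(e_i)\xi_i$. The $z_i$ are uniform on $\{-1,1\}^d$ and independent of the exponential variables $|e_i|$, and $Z_n=n^{-1}\sum_iz_i$. Since $\phi(X_i,\theta)=|e_i|-z_i^\top\theta+2(z_i^\top\theta-|e_i|)_+$, the function $\log(\diff Q_n/\diff R_n)$ is equal, up to an additive constant, to
$$H(\theta)=\frac n2\|\theta\|^2-2\sum_{i=1}^n(z_i^\top\theta-|e_i|)_+ .$$
Draw $\theta$ and $\theta'$ independently from $R_n=\mathcal N_d(Z_n,I_d/n)$. Then $(z_1,\ldots,z_n,\theta,\theta')$ is independent of the $|e_i|$. If $\TV(Q_n,R_n)\to0$ in probability, then $H(\theta)-H(\theta')\to0$ in probability. We show that this fails.

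Let $I=\{i:\eta\leq z_i^\top\theta\leq2\eta,\ z_i^\top\theta'\leq0\}$. Given $z_1,\ldots,z_n$, the variables $z_i^\top\theta$ and $z_i^\top\theta'$ are independent with law $\mathcal N(z_i^\top Z_n,\eta^2)$. Moreover,
$$\E[(z_i^\top Z_n)^2]=\frac{d^2+(n-1)d}{n^2}\leq2\eta^2 .$$
Hence, $\PP(i\in I)\geq2c_1$ for a universal $c_1>0$. Since $|I|\leq n$, it follows that $\PP(|I|\geq c_1n)\geq c_1$.

On that event, condition on everything except $(|e_i|)_{i\in I}$. Then $H(\theta)-H(\theta')$ is a constant minus $\sum_{i\in I}2(z_i^\top\theta-|e_i|)_+$. The terms are independent and bounded by $4\eta$, and each has variance at least $c\eta^3$. Their total variance $s^2$ is at least $cn\eta^3=c\sqrt{d^3/n}$, which is bounded away from $0$. By the Berry-Esseen theorem, the conditional probability that $|H(\theta)-H(\theta')|\leq t$ is at most $C(t+\eta)/s$. This is at most $1/2$ for a small fixed $t>0$ and all large $n$. Therefore, $\PP(|H(\theta)-H(\theta')|>t)\geq c_1/2$ along the subsequence.
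\end{proof}

\section{Conclusion}

For log-concave posteriors with a non-smooth loss, the Bernstein-von Mises phenomenon has three critical dimensions. They are $n^{1/3}$ for the full posterior, $n^{1/2}$ for fixed events and $n$ for marginals of fixed dimension, the last two up to logarithms. The spectral gap remains of order at least $n$ over the whole range, for every log-concave prior.

Three questions remain. We do not know whether the logarithmic factors are needed. Our bound on the subgradients, although it may grow with $n$, is stronger than the second moment condition that suffices in fixed dimension \cite{brunel}. Finally, in asymmetric models with $d\gg\sqrt n$, Corollary~\ref{cor:cover} reduces the calibration of credible intervals to the estimation of the deterministic number $v_n^\top\beta_n$, which we have not addressed.

\appendix

\section{Proof of Theorem~\ref{thm:gap}}\label{app:gap}

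We use E.~Milman's theorem \cite{milman09} in the following form. There is a universal constant $C_*\geq1$ such that every log-concave probability density $\nu$ on $\R^d$ satisfies
\begin{equation}\label{eq:milman}
C_P(\nu)\leq C_*\sup\{\Var_\nu(f): f\text{ is $1$-Lipschitz}\}.
\end{equation}

\begin{proposition}\label{prop:gap}
Under Assumption~\ref{ass:main}, $\PP(C_P(\mu_m)>C/n)$ is negligible for $m\in\{n-1,n\}$.
\end{proposition}

This implies Theorem~\ref{thm:gap}. Indeed, outside an event of negligible probability, Proposition~\ref{prop:gap} and Lemma~\ref{lem:loc} show that $Q_n$ is proper and that every $1$-Lipschitz $f$ satisfies
$$\Var_{Q_n}(f)\leq Q_n\big((f-\mu_n(f))^2\big)\leq\Var_{\mu_n}(f)+Q_n\big((1+\|\theta\|)^2\one_{\theta\notin D}\big)\leq C/n .$$
We conclude with \eqref{eq:milman}.

The idea behind Proposition~\ref{prop:gap} is the following. An eigenfunction with a small eigenvalue sees little curvature from the observations in the sample. Yet it sees the population curvature from a fresh observation, and adding that observation hardly moves it. Since the observations are exchangeable, such eigenfunctions must be rare.

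\subsection{Smoothing and spectral preliminaries}

Let $B=B_{\rho/2}$. It is enough to prove Proposition~\ref{prop:gap} when $D=B$, the loss is smooth in $\theta$ and $V$ is an arbitrary smooth convex function, using only the three bounds of Assumption~\ref{ass:main} on $B$, with $u=0$. Indeed, mollifying $\phi$ preserves these bounds. The function equal to $V$ on $D$ and to $\infty$ elsewhere is a pointwise limit of smooth, non-negative convex functions, namely mollified Moreau envelopes. The corresponding posteriors converge to $\mu_m$ in total variation. The constant $C_P$ is lower semicontinuous under this convergence, and Fatou's lemma transfers the probability bound.

Let $\nu\propto e^{-F}\one_B$ with $F$ smooth and convex. Let $\cL=-\Delta+\nabla F^\top\nabla$, with Neumann boundary conditions, and write $\|\cdot\|_p$ for the norm of $L^p(\nu)$. We recall some standard facts.
\begin{itemize}
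\item The operator $\cL$ has discrete spectrum and smooth eigenfunctions, and its first non-zero eigenvalue is $1/C_P(\nu)$. If $f$ is smooth with zero normal derivative and $g$ is Lipschitz, then $\nu(g\cL f)=\nu(\nabla g^\top\nabla f)$.
\item For such $f$, the Reilly formula \cite{kolesnikov} and the convexity of $B$ give
\begin{equation}\label{eq:reilly}
\|\cL f\|_2^2\geq\nu\big(\|\nabla^2f\|_{\mathrm{HS}}^2\big)+\nu\big(\nabla f^\top\nabla^2F\,\nabla f\big).
\end{equation}
\item If $\nabla^2F\succeq\delta I_d$ with $\delta>0$, then $C_P(\nu)\leq1/\delta$ and $\|\nabla e^{-s\cL}f\|\leq e^{-s\cL}\|\nabla f\|$ pointwise. Moreover, $e^{-s\cL}$ is a contraction from $L^2(\nu)$ to $L^4(\nu)$ when $e^{2\delta s}=3$ \cite{bgl,wang}.
\end{itemize}
Let $\cS_\nu(a)$ be the span of the eigenfunctions with eigenvalues in $(0,a]$, let $N_\nu(a)$ be its dimension, and put $\sigma(\nu)=C_P(\nu)^{-1/2}$. Sharper versions of part (a) below can be found in \cite{milman18}.

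\begin{lemma}\label{lem:spec}
\begin{itemize}
\item[(a)] If $\nabla^2F\succeq\delta I_d$, then $1+N_\nu(a)\leq(d+1)^{a/\delta}$, and $\|\nabla f\|_4\leq3^{a/(2\delta)}\|\nabla f\|_2$ for all $f\in\cS_\nu(a)$.
\item[(b)] Let $\varphi$ be smooth and $L$-Lipschitz, and let $f$ be smooth with zero normal derivative. Let $\chi$ be Lipschitz, with $0\leq\chi\leq\one_A$ and $\|\nabla\chi\|\leq\ell\one_A$ almost everywhere, for some set $A$. Then
$$\nu\big(\chi\,\nabla f^\top\nabla^2\varphi\,\nabla f\big)\leq2L\|\cL f\|_2\|\one_A\nabla f\|_2+L\ell\|\one_A\nabla f\|_2^2 .$$
\item[(c)] If $\nu'$ is another measure of the same form as $\nu$ and $\log(\diff\nu'/\diff\nu)$ is $\ell$-Lipschitz, then $|\sigma(\nu)-\sigma(\nu')|\leq\ell/2$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) We have $N_\nu(a)=0$ for $a<\delta$. Let $a\geq\delta$ and $0\neq f\in\cS_\nu(a)$. By \eqref{eq:reilly},
$$\sum_{i=1}^d\|\nabla\partial_if\|_2^2\leq(a-\delta)\sum_{i=1}^d\|\partial_if\|_2^2 .$$
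So the $\partial_if$ cannot all be orthogonal to both the constants and $\cS_\nu(a-\delta)$. Hence $N_\nu(a)\leq d(1+N_\nu(a-\delta))$, and the first bound follows by induction. For the second, take $e^{2\delta s}=3$ and write $f=e^{-s\cL}g$ with $g\in\cS_\nu(a)$. Then $\|\nabla f\|_4\leq\|\nabla g\|_2\leq e^{sa}\|\nabla f\|_2$.

(b) Integration by parts with $g=\chi\,\nabla\varphi^\top\nabla f$ shows that the left-hand side equals
$$\nu\big((\nabla\varphi^\top\nabla f)(\chi\cL f-\nabla\chi^\top\nabla f)\big)-\nu\big(\chi\,\nabla\varphi^\top\nabla^2f\,\nabla f\big).$$
We conclude by the Cauchy-Schwarz inequality and \eqref{eq:reilly}.

(c) Let $w=\diff\nu'/\diff\nu$, and let $f$ lie in the plane spanned by $1$ and a first non-constant eigenfunction for $\nu'$. Then $\|f\sqrt w\|_2=\|f\|_{L^2(\nu')}$ and $\|\nabla(f\sqrt w)\|_2\leq(\sigma(\nu')+\ell/2)\|f\|_{L^2(\nu')}$. By the min-max principle, $\sigma(\nu)\leq\sigma(\nu')+\ell/2$. The roles of $\nu$ and $\nu'$ are symmetric.
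\end{proof}

\subsection{Adding one observation}

Fix a universal constant $M$ with $M^2\geq10C_*$ and a large constant $C_2$, and set
$$\Lambda=\frac n{128K},\qquad \delta=\frac\Lambda M,\qquad J=\lceil C_2\log n\rceil .$$
Let $f_1,f_2,\ldots$ be a basis of $\cS_\nu(a)$ made of eigenfunctions and orthonormal for the inner product $\nu(\nabla f^\top\nabla g)$. We define
$$T_\nu(a,x)=\sum_{j\leq N_\nu(a)}\nu\big(\nabla f_j^\top\nabla^2\phi(x,\cdot)\nabla f_j\big)\geq0 .$$
This is a trace, so it does not depend on the choice of basis.

\begin{lemma}\label{lem:step}
Let $\nu\propto e^{-F}\one_B$ be deterministic, with $\nabla^2F\succeq\delta I_d$, and let $\nu'\propto e^{-\phi(X,\cdot)}\nu$. Let $0<a<a'\leq\Lambda$ with $a'-a=\Lambda/(2J)$. Then, for every measurable $\cG\subseteq\mathcal X$,
$$4\,\E\big[T_{\nu'}(a',X)\one_{X\in\cG}\big]\geq N_\nu(a)\Big(\frac1{4K}-n\,\PP(X\notin\cG)\Big).$$
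\end{lemma}

\begin{proof}
Write $\varphi=\phi(X,\cdot)$, $w=\diff\nu'/\diff\nu$ and $N=N_\nu(a)$. Let $f_1,\ldots,f_N$ be a basis of $\cS_\nu(a)$ as above, with eigenvalues $\lambda_j$. Consider the non-negative quadratic forms
$$q(f)=\nu(\nabla f^\top\nabla^2\varphi\,\nabla f),\qquad q'(f)=\nu'(\nabla f^\top\nabla^2\varphi\,\nabla f).$$
Since $C_P(\nu)\leq1/\delta$, Lemma~\ref{lem:weight} applies to $w$. By Lemma~\ref{lem:spec}(a), $\|\nabla f\|_4\leq C\|\nabla f\|_2$ on $\cS_\nu(a)$.

\emph{The old eigenfunctions see the curvature of $\varphi$.} Let $\chi=(1/2-w)_+$, so that $w\geq1/2-\chi$. We apply Lemma~\ref{lem:spec}(b) with $A=\{w<1/2\}$ and $\ell=L$. We have $\|\cL f_j\|_2\leq\sqrt\Lambda$ and $\|\one_A\nabla f_j\|_2\leq C\nu(A)^{1/4}=\negl$. Therefore,
\begin{equation}\label{eq:main}
q'(f_j)\geq q(f_j)/2-\negl .
\end{equation}
Moreover, $\E[q(f_j)]\geq1/K$ by Assumption~\ref{ass:main}. Lemma~\ref{lem:spec}(b) with $\chi=1$ gives $q(f_j)\leq2L\sqrt\Lambda\leq n$.

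\emph{They are close to the new low eigenspace.} Let $\cL'=\cL+\nabla\varphi^\top\nabla$ be the operator associated with $\nu'$. Let $\Pi$ be its spectral projection on $[0,a']$, and put $r_j=f_j-\Pi f_j$. Since $(\cL'-\lambda_j)f_j=\nabla\varphi^\top\nabla f_j$, the spectral theorem gives
$$\|\cL'r_j\|_{L^2(\nu')}\leq\sup_{\lambda>a'}\frac\lambda{\lambda-\lambda_j}\,\|\nabla\varphi^\top\nabla f_j\|_{L^2(\nu')}\leq2J\,\|\nabla\varphi^\top\nabla f_j\|_{L^2(\nu')} .$$
As $f_j$ does not depend on $X$,
$$\E\big[\|\nabla\varphi^\top\nabla f_j\|_{L^2(\nu')}^2\big]\leq2K+L^2\,\E\|w-\tilde w\|_2\,\|\nabla f_j\|_4^2\leq3K .$$
Now apply Lemma~\ref{lem:spec}(b) to $\nu'$ with $\chi=1$, and use $\|\nabla r_j\|_{L^2(\nu')}\leq\delta^{-1/2}\|\cL'r_j\|_{L^2(\nu')}$. We get
\begin{equation}\label{eq:err}
\E[q'(r_j)]\leq24KL\delta^{-1/2}J^2\leq C\eta\log^2n .
\end{equation}

\emph{Comparison of the traces.} For $f\in\cS_\nu(a)$,
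$$\nu'(\|\nabla\Pi f\|^2)\leq\nu'(\|\nabla f\|^2)\leq\tfrac32\|\nabla f\|_2^2+\|w-\tilde w\|_2\|\nabla f\|_4^2\leq2\|\nabla f\|_2^2 .$$
So, modulo constants, $\Pi$ maps $\cS_\nu(a)$ into $\cS_{\nu'}(a')$ with norm at most $\sqrt2$ for the two gradient inner products. Since $q'\geq0$, this implies $\sum_jq'(\Pi f_j)\leq2T_{\nu'}(a',X)$. Using $q'(f_j)\leq2q'(\Pi f_j)+2q'(r_j)$ and \eqref{eq:main}, we obtain
$$4T_{\nu'}(a',X)\geq\sum_{j=1}^N\big(q(f_j)/2-2q'(r_j)-\negl\big).$$
Multiply by $\one_{X\in\cG}$ and take expectations. By \eqref{eq:err}, each term contributes at least $1/(2K)-n\PP(X\notin\cG)-C\eta\log^2n-\negl$. The lemma follows from \eqref{eq:regime}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:gap}}

We treat $\mu_n$. The case of $\mu_{n-1}$ follows by replacing $n$ with $n-1$.

For $m\geq n$, draw $\theta\sim\mu_m$ and then $y\sim\mathcal N_d(\theta,I_d/\delta)$. Let $p_m$ be the density of $y$, and let $\mu_m^y\propto e^{-\delta\|\theta-y\|^2/2}\mu_m$ be the conditional law of $\theta$ given $y$. Its potential has Hessian at least $\delta I_d$. Set $\sigma_1=\sqrt{\delta/(2C_*+1)}$ and, for $n\leq m\leq n+J$,
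$$a_m=\frac\Lambda2\Big(1+\frac{m-n}J\Big),\qquad \cA_m=\Big\{\sigma(\mu_m)\geq\frac{\sigma_1-(m-n)L}2\Big\},$$
$$\alpha_m=\E\Big[\one_{\cA_m}\int N_{\mu_m^y}(a_m)\,p_m(y)\diff y\Big].$$
By Lemma~\ref{lem:spec}(c), $\cA_m\subseteq\cA_{m+1}$. By \eqref{eq:regime}, $JL\leq\sigma_1/2$, so $C_P(\mu_m)\leq16/\sigma_1^2\leq C/n$ on $\cA_m$. By Lemma~\ref{lem:spec}(a), all the counts $N_{\mu_m^y}(a_m)$ are at most $(n+1)^M$.

\emph{Step 1: $\alpha_n$ is negligible.} Let $n\leq m<n+J$. Summing \eqref{eq:reilly} over a basis of $\cS_{\mu_{m+1}^y}(a_{m+1})$ and using the convexity of $V$, we get
$$\sum_{i=1}^{m+1}T_{\mu_{m+1}^y}(a_{m+1},X_i)\leq\Lambda\,N_{\mu_{m+1}^y}(a_{m+1}).$$
The objects $\mu_{m+1}^y$, $p_{m+1}$ and $\cA_{m+1}$ are symmetric in $X_1,\ldots,X_{m+1}$. Hence,
\begin{equation}\label{eq:upper}
\E\Big[\one_{\cA_{m+1}}\int T_{\mu_{m+1}^y}(a_{m+1},X_{m+1})\,p_{m+1}(y)\diff y\Big]\leq\frac{\Lambda\,\alpha_{m+1}}{m+1}\leq\frac{\alpha_{m+1}}{128K}.
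\end{equation}

To bound the left-hand side from below, condition on $X_1,\ldots,X_m$ and assume that $\cA_m$ holds. Let $w=\diff\mu_{m+1}/\diff\mu_m$, so that $p_{m+1}(y)=\mu_m^y(w)\,p_m(y)$. Let $\cG_y$ be the set of values of $X_{m+1}$ for which $\mu_m^y(w)\geq1/4$. Outside $\cG_y$, Markov's inequality gives $\mu_m^y(w<1/2)\geq1/2$. By Lemma~\ref{lem:weight},
$$\int\one_{X_{m+1}\notin\cG_y}\,p_m(y)\diff y\leq2\mu_m(w<1/2)=\negl .$$
For each $y$, we apply Lemma~\ref{lem:step} with $\nu=\mu_m^y$ and $\cG=\cG_y$. Then $\nu'=\mu_{m+1}^y$, and $p_{m+1}(y)\geq p_m(y)/4$ on $\cG_y$. It follows that the left-hand side of \eqref{eq:upper} is at least $\alpha_m/(64K)-\negl$. We have proved that
$$\alpha_m\leq\alpha_{m+1}/2+\negl .$$
Iterating gives $\alpha_n\leq2^{-J}(n+1)^M+\negl$, which is negligible.

\emph{Step 2: removing the conditioning.} Suppose that $\int N_{\mu_n^y}(\Lambda/2)\,p_n(y)\diff y\leq M^{-2}$. Let $f$ be $1$-Lipschitz and put $\bar f(y)=\mu_n^y(f)$. Then $\nabla\bar f(y)=\delta\,\Cov_{\mu_n^y}(f,\theta)$, so $\|\nabla\bar f(y)\|\leq\delta\,C_P(\mu_n^y)$. This is always at most $1$, and it is at most $2/M$ when $N_{\mu_n^y}(\Lambda/2)=0$. Thus $\int\|\nabla\bar f\|^2p_n\leq5/M^2$.

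Poincar\'e constants are subadditive under convolution, so $C_P(p_n)\leq C_P(\mu_n)+1/\delta$. By the law of total variance,
$$\Var_{\mu_n}(f)\leq\frac1\delta+\frac5{M^2}\Big(C_P(\mu_n)+\frac1\delta\Big).$$
Since $C_P(\mu_n)<\infty$ and $5C_*/M^2\leq1/2$, \eqref{eq:milman} yields $C_P(\mu_n)\leq(2C_*+1)/\delta$, that is, $\sigma(\mu_n)\geq\sigma_1$. By Markov's inequality, we conclude that
\begin{equation}\label{eq:window}
\PP\big(\sigma_1/2\leq\sigma(\mu_n)<\sigma_1\big)\leq M^2\alpha_n=\negl ,
\end{equation}
uniformly over all smooth convex $V$.

\emph{Step 3: a continuity argument.} For $j=0,\ldots,n$, let $\sigma^{(j)}$ be the value of $\sigma(\mu_n)$ when $V$ is replaced by $V+j\|\theta\|^2/2$. Then $\sigma^{(n)}\geq\sqrt n\geq\sigma_1$. By Lemma~\ref{lem:spec}(c), $|\sigma^{(j+1)}-\sigma^{(j)}|\leq1/2\leq\sigma_1/2$. If $\sigma^{(0)}<\sigma_1$, the largest $j$ with $\sigma^{(j)}<\sigma_1$ therefore satisfies $\sigma^{(j)}\geq\sigma_1/2$. By \eqref{eq:window} and a union bound over $j$, this has negligible probability. Since $\sigma_1^2\geq cn$, the proposition is proved. \qed

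\section{Intermediate lemmas}\label{app:lemmas}

In this section, Assumption~\ref{ass:main} and the reduction of Section~\ref{sec:notation} are in force. Nothing from Appendix~\ref{app:gap} is used.

\begin{lemma}\label{lem:loc}
For $m\in\{n-1,n\}$, we have $\E[\mu_m(\|\theta\|^4)]\leq C\eta^4$. Outside an event of negligible probability, $Q_n$ is proper and $Q_n((1+\|\theta\|^2)\one_{\theta\notin D})$ is negligible.
\end{lemma}

\begin{proof}
Let $\Psi_i(\theta)=\phi(X_i,\theta)-\phi(X_i,0)-\theta^\top U(X_i)\geq0$, $\Psi=\sum_{i\leq m}\Psi_i$ and $S=\sum_{i\leq m}U(X_i)$. Consider the measures $\pi=e^{-V}\diff\theta$ and $\tilde Q=e^{-S^\top\theta-\Psi}\pi$.

For $\theta\in B_\rho$, convexity gives $\Psi_i(\theta)\leq\theta^\top(\nabla\phi(X_i,\theta)-U(X_i))$. Hence,
$$\Psi_i(\theta)\leq2L\|\theta\|,\qquad \E[\Psi_i(\theta)^2]\leq4K\|\theta\|^2,\qquad \frac{\|\theta\|^2}{2K}\leq\E[\Psi_i(\theta)]\leq\frac{K\|\theta\|^2}2 .$$
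Let $\lambda=1/(8K^2)$ and $\kappa=1/(64K^3)$. Since $e^{-x}\leq1-x+x^2/2$ for $x\geq0$, we have $\E[e^{-\Psi(\theta)}]\leq\E[e^{-\lambda\Psi(\theta)}]\leq e^{-\kappa n\|\theta\|^2}$.

Choose a constant $a\in(0,1)$ with $\kappa a/10+Ka^2\leq\kappa/8$. Let $C_3\eta\leq r\leq\rho/5$, where $C_3$ is a large constant. Each of the following events fails with probability at most $2e^{-cr^2/\eta^2}$.
\begin{itemize}
\item $\|S\|\leq\kappa nr/10$. This is Hoeffding's inequality in Hilbert spaces \cite{pinelis}.
\item $\int_{B_{5r}\setminus B_r}e^{-\Psi}\diff\pi\leq e^{-3\kappa nr^2/4}\pi(B_{5r})$. This is Markov's inequality, together with $n\geq\eta^{-2}$.
\item The $\pi$-average of $\Psi$ over $B_{ar}$ is at most $Kna^2r^2$. Indeed, it is a sum of independent variables in $[0,2Lar]$ with total mean at most $Kna^2r^2/2$. The Chernoff bound gives a failure probability at most $e^{-cnr/L}$, and $nr/L\geq r^2/\eta^2$.
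\end{itemize}
Since $V$ is non-decreasing along rays from $0$, we have $\pi(B_{5r})\leq(5/a)^d\pi(B_{ar})$. On the three events, applying Jensen's inequality on $B_{ar}$ to the denominator,
$$\epsilon:=\frac{\tilde Q(B_{5r}\setminus B_r)}{\tilde Q(B_r)}\leq\frac{e^{-\kappa nr^2/4}\,\pi(B_{5r})}{e^{-\kappa nr^2/8}\,\pi(B_{ar})}\leq e^{-cnr^2}\leq\frac12,$$
where we used $nr^2\geq C_3^2d$.

To control the whole tail, we use Borell's argument \cite{borell}. For $t\geq1$, let $A_t=B_{2tr}\setminus B_{tr}$. Then $\frac2{t+1}A_t+\frac{t-1}{t+1}B_r\subseteq B_{5r}\setminus B_r$. Since $\tilde Q$ is log-concave, $\tilde Q(A_t)\leq\epsilon^{(t+1)/2}\tilde Q(B_r)$. Summing over $t=1,2,4,\ldots$ yields
$$\int_{\|\theta\|>r}(1+\|\theta\|^2)\diff\tilde Q\leq Ce^{-cnr^2}\,\tilde Q(B_r).$$
Taking $r=\rho/5$ proves the claim on $Q_n$. Since $B_r\subseteq D$, we also get $\E[\mu_m(\|\theta\|>r)]\leq Ce^{-cr^2/\eta^2}$ for $C_3\eta\leq r\leq\rho/5$. As $D\subseteq B_{\rho/2}$, this extends to all $r\geq0$ after adjusting the constants. Integrating against $4r^3\diff r$ gives the moment bound.
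\end{proof}

\begin{lemma}\label{lem:weight}
Let $\nu$ be a probability density on $B_{\rho/2}$ with $C_P(\nu)\leq C/n$. Let $\varphi$ be $L$-Lipschitz, let $w=e^{-\varphi}/\nu(e^{-\varphi})$, and let $\tilde w$ be $w$ clipped to $[1-\tau,1+\tau]$, where $\tau=C_1\eta\log n$. Then $\nu(|w-1|>\tau)$ and $\|w-\tilde w\|_{L^2(\nu)}$ are negligible, uniformly in $\nu$ and $\varphi$. Moreover, almost everywhere, $|v^\top\nabla\tilde w|\leq2|v^\top\nabla\varphi|$ for all $v$.
\end{lemma}

\begin{proof}
A Poincar\'e inequality implies exponential concentration of Lipschitz functions \cite{gromov}. Here, it gives $\nu(e^{c|\varphi-\nu(\varphi)|/\eta})\leq2$. By Jensen's inequality, $1\leq\nu(e^{-(\varphi-\nu(\varphi))})\leq2^{\eta/c}$, and hence $\nu(e^{c|\log w|/\eta})\leq4$. Since $\eta$ is small, $\nu(w^4)\leq4$ and $\nu(|w-1|>\tau)\leq4e^{-c\tau/(2\eta)}=4n^{-cC_1/2}$. The bound in $L^2(\nu)$ follows from $|w-\tilde w|\leq(1+w)\one_{|w-1|>\tau}$ and the Cauchy-Schwarz inequality. Finally, $\nabla\tilde w=-w\nabla\varphi\,\one_{|w-1|<\tau}$ almost everywhere.
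\end{proof}

\begin{lemma}\label{lem:dual}
Let $\nu$ be a probability density on $B_{\rho/2}$. Let $a(x,\theta)$ be bounded, measurable and Lipschitz in $\theta$, uniformly in $x$. Assume that $\E[(v^\top\nabla a(X,\theta))^2]\leq s(\theta)$ for almost all $\theta$ and all unit vectors $v$. Then, for every deterministic $f\in L^2(\nu)$,
$$\E\big[\Cov_\nu(a(X,\cdot),f)^2\big]\leq C_P(\nu)\,\nu(s)\,\Var_\nu(f).$$
\end{lemma}

\begin{proof}
Let $\E[\psi(X)^2]=1$ and put $a_\psi(\theta)=\E[\psi(X)a(X,\theta)]$. By the Cauchy-Schwarz inequality, $\|\nabla a_\psi\|^2\leq s$ almost everywhere. Hence,
$$\big(\E[\psi(X)\Cov_\nu(a(X,\cdot),f)]\big)^2=\Cov_\nu(a_\psi,f)^2\leq C_P(\nu)\,\nu(s)\,\Var_\nu(f).$$
Take the supremum over $\psi$.
\end{proof}

\begin{lemma}\label{lem:h}
For all $\theta\in B_{\rho/2}$ and all unit vectors $v$,
$$\E|v^\top\nabla h(X,\theta)|\leq C\|\theta\|,\qquad \E|h(X,\theta)|\leq C\|\theta\|^2,\qquad \E[h(X,\theta)^2]\leq C\|\theta\|^2 .$$
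\end{lemma}

\begin{proof}
Integrating \eqref{eq:psd} along the segment $[0,\theta]$ gives $\E|v^\top(\nabla\phi^\epsilon(X,\theta)-\nabla\phi^\epsilon(X,0))|\leq K\|\theta\|$. At a fixed point of $B_{\rho/2}$, the difference between the right and left partial derivatives of $\phi(X,\cdot)$ is non-negative, and it has mean zero because $\Phi$ is differentiable. So the convex function $\phi(X,\cdot)$ is almost surely differentiable at $0$ and at $\theta$, and the mollified gradients converge at these points. Letting $\epsilon\to0$ proves the first bound. The other two follow from $h(X_1,\theta)=\Psi_1(\theta)-\|\theta\|^2/2$ and the estimates on $\Psi_1$ in the proof of Lemma~\ref{lem:loc}.
\end{proof}

\end{document}
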